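\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\level}{\mathsf{level}}
\newcommand{\slack}{\mathsf{slack}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Piv}{\mathsf{Pivots}}
\newcommand{\Bun}{\mathsf{Bunch}}
\newcommand{\Otilde}{\tilde{O}}
\newcommand{\eps}{\varepsilon}

\title{Fault-Tolerant Distance Labels and Oracles:\\ Optimal Stretch under Many Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Thorup--Zwick tradeoff between stretch and size survives a large number of vertex and edge failures in undirected weighted graphs, even for labeling schemes.

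For every fixed $k\ge 2$ and $\delta>0$, we assign labels of $f^{O(1)}\cdot n^{1/k+\delta}$ bits such that, for any set $F$ of at most $f$ failed vertices and edges, the labels of $s$, $t$ and $F$ determine the $s$-$t$ distance in $G\setminus F$ up to a factor of $2k-1$. The exponent of $f$ depends only on $k$ and $\delta$. For $f=n^{o(1)}$ the labels have $n^{1/k+o(1)}$ bits. Under the Erd\H{o}s girth conjecture, neither the stretch nor the exponent $1/k$ can be improved, even without failures. Earlier compact schemes for many failures with stretch independent of $f$ have stretch $O(k^4)$ for edge failures \cite{HLRS26} and $O(k^6)$ for vertex failures \cite{Long26}.

For $f=n^{o(1)}$ we also obtain an oracle with stretch $2k-1+\eps$, space $n^{1+1/k+o(1)}$ and query time $n^{o(1)}$.

The construction uses no expanders. Its main tool is a sunflower-type lemma for paths that keep their distance from the failures.
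\end{abstract}

\section{Introduction}

A \emph{fault-tolerant distance oracle} preprocesses an undirected graph $G$ on $n$ vertices. A query consists of vertices $s,t$ and a set $F$ of at most $f$ failed vertices or edges. The oracle has \emph{stretch} $\alpha$ if its answer lies between $\dist_{G\setminus F}(s,t)$ and $\alpha\cdot\dist_{G\setminus F}(s,t)$. A \emph{labeling scheme} is the more demanding variant in which the data is split into labels, and a query sees only the labels of $s$, $t$ and the members of $F$.

Without failures, the best possible tradeoff is known. Thorup and Zwick \cite{TZ05} achieve stretch $2k-1$ with labels of $\Otilde(n^{1/k})$ bits. They also show that, under the Erd\H{o}s girth conjecture, any stretch below $2k+1$ requires $\Omega(n^{1+1/k})$ bits in total. Fault-tolerant spanners keep stretch $2k-1$ with $O(f^{1-1/k}n^{1+1/k})$ edges \cite{BP19}, but they provide neither labels nor fast queries.

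\paragraph{Edge Failures.}
The oracle of Chechik, Langberg, Peleg and Roditty \cite{CLPR12} and the labels of Dory and Parter \cite{DP21} have nearly the Thorup--Zwick size, with stretch $(8k-2)(f+1)$. Haeupler, Long, Roeyskoe and Saranurak \cite{HLRS26} made the stretch independent of $f$, obtaining stretch $O(k^4)$ with $\Otilde(f^4n^{1/k})$-bit labels.

The known oracles with small stretch tolerate only $f=o(\log n/\log\log n)$ failures. Among them, the stretch-$(1+\eps)$ oracle of \cite{CCFK17} has at least quadratic size. The stretch-$(2k-1)$ oracle of \cite{BCCFKS23} has superlinear query time. The oracles of \cite{BCCCFKS23,BCCCFS24} for unweighted graphs reach stretch $3+\eps$ and sublinear query time, with space $n^{2-\Theta(1/f)}$.

\paragraph{Vertex Failures.}
Baswana and Khanna \cite{BK13} nearly match the Thorup--Zwick oracle for one failure in an unweighted graph. Duan, Gu and Ren \cite{DGR21} handle many failures in superquadratic space. The closest work to ours is that of Long \cite{Long26}, who obtains stretch $O(k^6)$ with an oracle of size $\Otilde(f^2n^{1+1/k})$ and with labels of $f^3n^{1/k}\log^{O(k)}n$ bits. He names the Thorup--Zwick tradeoff as the ideal target, and identifies four separate factors of $k$ that appear inherent to his approach. This leaves the following question.
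\begin{center}
\textit{Can stretch $2k-1$ be kept under $f$ failures,\\ with labels of about $n^{1/k}$ bits and an overhead polynomial in $f$?}
\end{center}

\subsection{Our Results}

The answer is yes for every fixed $k$, up to an arbitrarily small loss in the exponent of $n$. In this subsection, edge lengths are nonnegative, polynomially bounded integers, $F$ may contain both vertices and edges, and $c_k=2^{O(k)}$ depends only on $k$.

\begin{theorem}\label{thm:labels}
For all integers $k\ge2$, $f\ge1$ and every $\delta\in(0,1]$, there is a distance labeling scheme for $f$ failures with stretch $2k-1$ whose label size and query time are at most
\[
n^{1/k+\delta}\cdot(f\log n)^{c_k/\delta}.
\]
The labels are computed in randomized polynomial time. With probability at least $1-n^{-10}$, they answer all queries correctly.
\end{theorem}

Since the guarantee covers all queries at once, it also holds when the failures are chosen after seeing the labels. Taking $\delta=\sqrt{\log(f\log n)/\log n}$ gives the following.

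\begin{corollary}\label{cor:subpoly}
For fixed $k\ge2$ and $f=n^{o(1)}$, stretch $2k-1$ is achievable with labels of $n^{1/k+o(1)}$ bits.
\end{corollary}

Under the girth conjecture, stretch $2k-1$ needs labels of $\Omega(n^{1/k})$ bits, and any smaller stretch needs $\Omega(n^{1/(k-1)})$ bits. Both bounds hold already for $f=0$, and they are unconditional for $k\in\{2,3\}$. Thus Corollary~\ref{cor:subpoly} settles the tradeoff, up to $n^{o(1)}$ factors, for any subpolynomial number of failures. Theorem~\ref{thm:labels} also reaches polynomially many failures: for fixed $k$ and $\delta$, labels of $O(n^{1/k+2\delta})$ bits tolerate $n^{\Omega(1)}$ of them.

\paragraph{Oracles.}
Storing all labels gives an oracle with stretch $2k-1$. If the stretch is relaxed slightly, the factor $n^{1/k}$ disappears from the query time.

\begin{theorem}\label{thm:oracle}
Let $k\ge2$, $f\ge1$ and $\eps,\delta\in(0,1]$, and put $\Gamma=(f\log n/\eps)^{c_k/(\eps\delta)}$. There is a distance oracle for $f$ failures of size $n^{1+1/k+\delta}\,\Gamma$ that answers a query with stretch $2k-1$ in time $n^{1/k+\delta}\,\Gamma$, or with stretch $2k-1+\eps$ in time $n^{\delta}\,\Gamma$. The construction time and success probability are as in Theorem~\ref{thm:labels}.
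\end{theorem}

We do not obtain a bound of the form $\Otilde(f^{c}n^{1/k})$ with an absolute constant $c$. Our exponent of $f$ grows with $k$ and $1/\delta$, so the schemes of \cite{HLRS26,Long26} remain smaller when $f$ is a large power of $n$ or when $k$ is large. Whether stretch $2k-1$ is possible with such a bound remains open.

\subsection{Our Techniques}

\paragraph{Representative Families with a Margin.}
The fault-tolerant trees of \cite{CCFK17,DGR21} branch on the location of a \emph{failure}. They therefore have depth $f$ and size exponential in $f$. We branch on the location of the \emph{surviving path} instead, as in the sunflower lemma \cite{ER60} and in representative families \cite{Mon85}. Those classical tools are exponential in the number of vertices on the path. Our metric version (Lemma~\ref{lem:rep}) is exponential only in the number of balls needed to cover the path, provided that the balls stay free of failures when enlarged. We combine it with the sampling and ball-growing argument of Matou\v{s}ek \cite{Mat96} and Thorup and Zwick \cite{TZ05}.

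\paragraph{Cutting a Path at No Cost in Stretch.}
Following \cite{CCFK17,DGR21}, we divert a shortest path to vertices known to the failures whenever it comes close to one of them. For this we use the high-degree hierarchy of Duan and Pettie \cite{DP10} in the form given by \cite{DGR21}, together with Euler-tour intervals as in \cite{DP10,HLRS26,Long26}. We show that the diversions can be placed so that each remaining segment is covered by a constant number of safe balls. We also show that their cost is paid in full by a saving in the Thorup--Zwick analysis. The saving comes from intersecting two balls, an idea used for sparse graphs in \cite{AG13}.

\section{Overview}

We consider vertex failures only, and treat $k$ and $\delta$ as constants.

\subsection{Warm-Up: Paths Far from the Failures}

Suppose a $u$-$v$ path $P$ of length $d$ stays at distance $\Omega(d)$ from $F$. Then $P$ is covered by $O(1)$ balls that avoid $F$ even after a constant enlargement. Without knowing $F$ or $P$, we want to store a few short $u$-$v$ paths, one of which survives.

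Greedily pick short paths whose balls are pairwise far apart. If we find $f+1$ of them, one survives. Otherwise a ball of $P$ is close to a ball of a picked path, and we try all $O(f)$ possibilities for the latter. For the right guess, the surroundings of that ball contain no failure, so we may ignore them and start again. Each correct guess disposes of one ball of $P$. The recursion has constant depth and stores $f^{O(1)}$ paths.

The same works for paths from $u$ to a set of targets, which is what the Thorup--Zwick scheme needs. One difficulty is that the stored path keeps a smaller distance from $F$ than $P$ did. We therefore shrink the required margin by a constant factor in each of the $k$ rounds of ball growing.

\subsection{General Paths}

A shortest path in $G\setminus F$ may pass close to the failures many times. The hierarchy gives each vertex $x$ a \emph{safe radius} $D(x)$ with two properties. A subpath much shorter than the safe radii of its vertices lies in one safe ball of a suitable subgraph. Also, $x$ is joined in $G\setminus F$, by a path of length $O(D(x))$, to an \emph{anchor} whose data is stored in the label of a failure.

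We cut the path greedily into blocks, each lying in one safe ball. In every group of $M$ consecutive blocks we make only the cheapest diversion to an anchor. Each resulting segment has $O(M)$ blocks, so the warm-up applies to it. The diversions add an $O(1/M)$ fraction to the length, which gives stretch $2k-1+\eps$.

\subsection{Removing the Error}

Consider a segment of length $\ell$ whose longest edge has length $w$. If the balls around its two ends that reach its middle are both small, the two labels share a middle vertex and there is no loss. Otherwise ball growing has a head start. Either way the estimate is at most $(2k-1)\ell-(\ell-w)$. The cost of the diversions can be charged to edges that are not the longest in their segments, so this saving covers it.

\section{Preliminaries}

Graphs are simple and undirected, $n\ge4$, and logarithms are binary. We write $|P|$ for the length of a path $P$, and $P[x,y]$ for its subpath between $x$ and $y$. A vertex set is \emph{$F$-free} if it is disjoint from $F$. The distance to an empty set, or between different components, is $\infty$. We use one external result.

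\begin{theorem}[Sparse covers \cite{AP90}]\label{thm:cover}
Given a graph $H$ with at most $n$ vertices and positive edge lengths, a real $r>0$ and an integer $K\ge1$, one can compute in polynomial time a family of vertex sets, called clusters, with the following properties.
\begin{itemize}
\item Every ball of radius $r$ in $H$ is contained in a cluster.
\item For each cluster $C$, the graph $H[C]$ has a spanning tree of diameter at most $4Kr$.
\item Every vertex lies in at most $\omega=O(Kn^{1/K})$ clusters.
\end{itemize}
\end{theorem}

We call this family the \emph{$r$-cover} of $H$. Its spanning trees are shortest-path trees from the cluster centers.

\section{Vertex-Failure Distance Labeling Schemes}

This section proves the following theorem. Section~\ref{sec:edges} derives the results of the introduction from it.

\begin{theorem}\label{thm:main}
Let $G=(V,E)$ have edge lengths in $\{1,\dots,W\}$, where $W=\poly(n)$. Let $k\ge2$, $f\ge1$ and $\eps\in(0,1]$, and let $K\le\log n$ be a power of two. For some $\Gamma=(f\log n/\eps)^{2^{O(k)}K/\eps}$, one can compute in time $\poly(n)\cdot\Gamma$ vertex labels of $n^{1/k+9/K}\,\Gamma$ bits with two decoders. With probability at least $1-n^{-10}$, the following hold for all $s,t\in V$ and all $F\subseteq V$ with $|F|\le f$.
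\begin{itemize}
\item The \emph{full decoder} has stretch $2k-1$ and runs in time $n^{1/k+12/K}\,\Gamma$.
\item The \emph{fast decoder} has stretch $2k-1+\eps$ and runs in time $n^{12/K}\,\Gamma$, given random access to the labels.
\end{itemize}
\end{theorem}

\subsection{Building Blocks}

\paragraph{Parameters.}
The \emph{scales} are the powers of two from $1/(4K)$ to $2^{\lceil\log(nW)\rceil}$. Let $S=O(\log n)$ be their number. With $\omega$ as in Theorem~\ref{thm:cover}, put
\begin{align*}
\Delta&=\lceil fS\omega n^{1/K}\rceil+2, & L&=\lceil n^{1/k}\rceil, & a_j&=2\cdot25^{k-j}\quad(0\le j\le k),\\
A&=2a_0+1, & M&=2+\lceil16(2k-1)KA/\eps\rceil, & \mu&=4M+4.
\end{align*}

\subsubsection{The Hierarchies}

This is the construction of \cite{DP10,DGR21}, applied to sparse covers. Let $U_0=V$. For $i=0,\dots,K-1$, we obtain $U_{i+1}$ from $U_i$ as follows. Start with $Y_0=\emptyset$, and perform rounds $h=0,\dots,f$.
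\begin{enumerate}
\item Compute the $r$-cover of $G\setminus Y_h$ for every scale $r$. For each cluster $C$ meeting $U_i$, let $T_C$ be the smallest subtree of its spanning tree that contains $C\cap U_i$.
\item Let $H_h$ be the set of vertices of degree more than $\Delta$ in at least one of these trees. Put $Y_{h+1}=Y_h\cup H_h$.
\end{enumerate}
Now choose any one round $h$. Set $U_{i+1}=Y_h$ and $G_i=G\setminus U_{i+1}$. Keep the covers and trees of this round as those of \emph{level $i$}, and call the vertices of $H_h$ \emph{crowded}.

Each of the $(f+1)^K$ sequences of choices defines a \emph{hierarchy}. A hierarchy is \emph{good for $F$} if no vertex of $F$ is crowded at any level.

\begin{lemma}\label{lem:hierarchy}
Every hierarchy has $U_K=\emptyset$. Every $F$ with $|F|\le f$ has a good hierarchy.
\end{lemma}
\begin{proof}
A tree with $\lambda$ leaves has at most $\lambda/(\Delta-1)$ vertices of degree more than $\Delta$. The leaves of $T_C$ lie in $U_i$, and each vertex lies in at most $S\omega$ clusters of one round. Hence $|H_h|\le S\omega|U_i|/(\Delta-1)$. The set $U_{i+1}$ is a union of at most $f$ such sets. So it is empty if $U_i$ is empty, and otherwise $|U_{i+1}|<|U_i|/n^{1/K}$. It follows that $|U_K|<1$.

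At each level the sets $H_0,\dots,H_f$ are pairwise disjoint, so one of them avoids $F$. Choosing such a round at every level gives a good hierarchy.
\end{proof}

The remaining definitions refer to one hierarchy. Let $\level(x)$ be the largest $i$ with $x\in U_i$. A vertex of level at most $i$ belongs to $G_i$.

\begin{definition}[Safe Radius]
For $x\notin F$ with $i=\level(x)$, put $D(x)=\dist_{G_i}(x,F\cap V(G_i))$. Note that $1\le D(x)\le\infty$.
\end{definition}

\subsubsection{Pieces and Anchors}

For each tree $T_C$, list the vertices visited by an Euler tour. The list has fewer than $2n$ entries, and a vertex of degree $d$ occurs at most $d+1$ times. Split the list recursively into halves, down to single entries. Each interval that arises, including the whole list, is a \emph{piece}, and its first entry is its \emph{center}. The vertices of a piece form a subtree of $T_C$, since they are visited by a walk.

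The \emph{objects} of the hierarchy are the singletons $\{x\}$, the clusters and the pieces. Each has an identifier of $O(\log n)$ bits. A vertex that is not crowded belongs to at most
\[
\Lambda=O(KS\omega\Delta\log n)=f\,n^{3/K}\log^{O(1)}n
\]
objects. The \emph{anchors} of such a vertex $y$ are the following vertices, at most $2\Lambda$ in all:
\begin{itemize}
\item for each cluster $C\ni y$ that has a tree, the center of the whole tour of $T_C$;
\item for each piece that contains $y$ and has more than one entry, the centers of its two halves.
\end{itemize}

\begin{lemma}\label{lem:anchor}
Suppose the hierarchy is good for $F$, and let $x\notin F$ have $D(x)<\infty$. Then $x$ lies in an $F$-free piece whose center is an anchor of a vertex of $F$. The tree path from $x$ to this center has length at most $8K\cdot D(x)$.
\end{lemma}
\begin{proof}
Let $i=\level(x)$, and take the scale $r$ with $D(x)\le r<2D(x)$. Some cluster $C$ of the $r$-cover of $G_i$ contains the ball of radius $r$ around $x$. So $C$ contains a vertex $y\in F$. Since $x\in U_i$, the tree $T_C$ contains $x$, and its diameter is at most $4Kr\le8K\cdot D(x)$.

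Take the largest $F$-free piece containing a fixed occurrence of $x$ in the tour. If it is the whole tour, its center is an anchor of $y$. Otherwise it is a half of a piece that contains some $y'\in F$, and its center is an anchor of $y'$.
\end{proof}

\subsection{Routes and Their Representatives}

Fix a hierarchy and a set of \emph{sampled} pieces. The sampling is specified in Section~\ref{sec:labels}.

\subsubsection{Steps and Guards}

A \emph{step} is a path of $G$ between two distinct vertices $x$ and $x'$. It may be traversed in either direction. Each step carries at most two \emph{guards}, where a guard is a pair $(\theta,x)$ of a \emph{type} and a vertex. There are three kinds of steps.
\begin{itemize}
\item An \emph{edge step} is an edge $xx'$. Its guards are $(0,x)$ and $(0,x')$.
\item A \emph{hop} at level $i$ is a fixed shortest $x$-$x'$ path in $G_i$. Let $r$ be the least power of two that is at least its length. Its guards are $((i,r),x)$ and $((i,r),x')$.
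\item A \emph{piece step} is the tree path between two vertices of a sampled piece. It has no guards.
\end{itemize}
A \emph{route} is a possibly empty sequence of steps, each starting where the previous one ends. Its length is the total length of its steps.

There are at most $\tau=KS+1$ types. Each type $\theta$ defines a metric $d_\theta$ on $V$, with $\infty$ allowed as a value. For distinct $x$ and $y$, put $d_0(x,y)=\infty$ and $d_{(i,r)}(x,y)=\dist_{G_i}(x,y)/r$. The latter is $\infty$ if $x$ or $y$ is outside $G_i$.

\begin{definition}[Clearness]
Let $a>0$. A guard $(\theta,x)$ is \emph{$a$-clear} if $d_\theta(x,y)>a$ for all $y\in F$. A route is $a$-clear if all its guards are.
\end{definition}

\paragraph{Records.}
A route may have many vertices, so we store a short certificate for it. Each step is certified by a few objects that together contain its vertices. For an edge step we use the singletons of its ends. For a piece step we use its piece.

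For a hop of type $(i,r)$, split its vertices into at most $4K+1$ subpaths of length at most $r/(4K)$. For each subpath, use a cluster of the $r/(4K)$-cover of $G_i$ that contains it.

The \emph{record} of a route consists of its last vertex, its length, and the identifiers of the objects certifying its steps. The record is \emph{valid} if all these objects are $F$-free.

\begin{observation}\label{ob:valid}
If a route starts outside $F$ and its record is valid, then it is a walk in $G\setminus F$. If all sampled pieces are $F$-free, then every $2$-clear route has a valid record.
\end{observation}
\begin{proof}
The first claim holds because the objects cover the steps. For the second, only hops need an argument. A cluster certifying a hop of type $(i,r)$ meets the hop and has diameter at most $r$ in $G_i$. It therefore lies within distance $2r$ of an end of the hop, and so it is $F$-free.
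\end{proof}

\subsubsection{Representative Families}

Put $p=2k\mu$, $q=f\tau+1$ and $\Phi=(qp)^{p+1}$. A route with at most $k\mu$ steps has at most $p$ guards.

\begin{lemma}\label{lem:rep}
Let $u\in V$, $Z\subseteq V$, $1\le j\le k$ and $a>0$. Let $\mathcal R$ be the set of routes from $u$ to $Z$ with at most $j\mu$ steps. In time $\poly(n,p)\cdot\Phi$ one can compute a family $\Rep(u,Z,j,a)\subseteq\mathcal R$ of at most $\Phi$ routes with the following property. For every $F$ with $|F|\le f$ and every $5a$-clear route $R\in\mathcal R$, the family contains an $a$-clear route of length at most $|R|$.
\end{lemma}
\begin{proof}
Call two guards $(\theta,x)$ and $(\theta,x')$ of the same type \emph{near} if $d_\theta(x,x')\le2a$. Given a set $\Sigma$ of guards, call a guard \emph{protected} if it is near a member of $\Sigma$. The procedure $\textsc{Select}(\Sigma)$ works as follows.
\begin{enumerate}
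\item For $h=1,\dots,q$, let $R_h$ be a shortest route in $\mathcal R$ none of whose unprotected guards is near an unprotected guard of $R_1,\dots,R_{h-1}$. End the loop if there is no such route. Output the routes found.
\item If $|\Sigma|<p$, call $\textsc{Select}(\Sigma\cup\{g\})$ for each unprotected guard $g$ of each route found.
\end{enumerate}
The family is the entire output of $\textsc{Select}(\emptyset)$. The recursion has depth at most $p$ and branching at most $qp$, so it outputs at most $2q(qp)^p\le\Phi$ routes. To find $R_h$, delete the steps that carry a forbidden guard and run $j\mu$ rounds of Bellman--Ford on the remaining steps.

Fix $F$ and a $5a$-clear route $R\in\mathcal R$. Suppose that all members of $\Sigma$ are $3a$-clear, and that $R$ has $\nu\le p-|\Sigma|$ unprotected guards. We show by induction on $\nu$ that $\textsc{Select}(\Sigma)$, including its recursive calls, outputs an $a$-clear route of length at most $|R|$. The lemma is the case $\Sigma=\emptyset$.

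\medskip\noindent\underline{Case 1.} Some unprotected guard $g$ of $R$ is near an unprotected guard $g'$ of some $R_h$. Then $\nu\ge1$, so $|\Sigma|<p$ and $\textsc{Select}(\Sigma\cup\{g'\})$ is called. Since $g$ is $5a$-clear, $g'$ is $3a$-clear. In this call $g$ is protected, so the induction hypothesis applies.

\medskip\noindent\underline{Case 2.} There is no such pair. This includes the case $\nu=0$. Then $R$ is a candidate in every iteration, so all of $R_1,\dots,R_q$ exist and have length at most $|R|$. Their protected guards are $a$-clear, being near $3a$-clear guards.

For a type $\theta$ and a failure $y\in F$, say that $(\theta,y)$ \emph{spoils} $R_h$ if $R_h$ has an unprotected guard $(\theta,x)$ with $d_\theta(x,y)\le a$. Any two such guards are near, so $(\theta,y)$ spoils $R_h$ for at most one index $h$. There are at most $f\tau<q$ pairs $(\theta,y)$. Hence some $R_h$ is not spoiled, and it is $a$-clear.
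\end{proof}

\subsection{The Labels and the Query Algorithm}\label{sec:labels}

\paragraph{Trials.}
For each hierarchy we perform $N=16f^2\Lambda^2\lceil(f+14)\ln(n+1)\rceil$ independent \emph{trials}. A trial makes the following independent random choices.
\begin{itemize}
\item Each piece is sampled with probability $1/(2f\Lambda)$. The aim, as in \cite{DK11}, is to keep two wanted pieces while missing all damaged ones.
\item For $0\le b\le\lfloor\log n\rfloor$, a set $Z_b$ contains each vertex with probability $2^{-b}$. In particular $Z_0=V$.
\item Each vertex $x$ receives a uniformly random \emph{bucket} $\beta(x)\in\{1,\dots,32L\}$.
\end{itemize}
For each vertex $u$ and bucket $e$, the trial defines
\[
\Piv(u)=\bigcup_{b,j,a}\Rep(u,Z_b,j,a),\qquad
\Bun(u,e)=\bigcup_{b,j,a}\Rep\bigl(u,Z_b\cap\beta^{-1}(e),j,a\bigr).
\]
The unions range over all $b$, all $1\le j\le k$ and all $a\in\{2\cdot5^h:0\le h\le2k\}$. We store these lists as records, adding to each record the bucket of its last vertex. The \emph{table} of $u$ for a hierarchy consists of these lists for all $N$ trials.

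\paragraph{Labels.}
For each hierarchy, the label of $y$ stores the name and table of $y$, and whether $y$ is crowded. If $y$ is not crowded, it also stores the identifiers of all objects containing $y$, and the names and tables of all anchors of $y$.

\paragraph{Estimates.}
Consider a hierarchy that is good for $F$. The labels of $F$ list all objects that meet $F$, so we can test any record for validity. Let $u,v\notin F$ be vertices whose tables are available. A \emph{match} is a pair of valid records, one of $u$ and one of $v$, with the same last vertex. Its \emph{value} is the sum of the two lengths. The decoders search for matches in every trial.
\begin{itemize}
\item The fast decoder compares each record in $\Piv(u)$, with last vertex $c$ say, to all records in $\Bun(v,\beta(c))$. It does the same with $u$ and $v$ exchanged.
\item The full decoder also compares all of $\Bun(u,e)$ to all of $\Bun(v,e)$, for every bucket $e$.
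\end{itemize}
The decoder's \emph{estimate} for $u,v$ is the least value found, or $\infty$ if there is no match.

\paragraph{The Query Algorithm.}
Return $\infty$ if $s$ or $t$ has failed. Otherwise pick the first hierarchy that is good for $F$. The \emph{query graph} is the complete graph on $s$, $t$ and the anchors of the vertices of $F$, with failed vertices left out. Its edge lengths are the estimates. Return the $s$-$t$ distance in the query graph.

By Observation~\ref{ob:valid}, every match describes a walk in $G\setminus F$. So the answer is never below $\dist_{G\setminus F}(s,t)$, whatever the random choices were.

\subsection{Upper Bounding the Answer}

\subsubsection{One Clear Route}

\begin{lemma}\label{lem:pair}
Fix a hierarchy good for $F$, and condition on the sampled pieces of a trial. Suppose all of them are $F$-free. Let $u,v\notin F$. Suppose there are $a_0$-clear routes from $u$ to a vertex $z$ and from $z$ to $v$, with at most $\mu$ steps in total and with lengths at most $\ell_1$ and $\ell_2$. Put $\ell=\ell_1+\ell_2$. With probability at least $1/2$, the full decoder finds in this trial a match of value at most
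\[
(2k-1)\ell-2\min\{\ell_1,\ell_2\}.
\]
If $z=u$, the same holds for the fast decoder.
\end{lemma}
\begin{proof}
For $1\le j\le k$, put $\rho_j=\max\{\ell_1,\ell_2\}+(j-1)\ell$. For $w\in\{u,v\}$, let $X_j(w)$ be the set of last vertices of the $a_j$-clear routes from $w$ that have at most $j\mu$ steps and length at most $\rho_j$. Put $X_j=X_j(u)\cup X_j(v)$. These sets are nonempty and do not depend on the $Z_b$ or on $\beta$. All routes used below are $2$-clear, so their records are valid by Observation~\ref{ob:valid}.

\medskip\noindent\underline{Case 1: $|X_1|\le L$.}
With probability at least $31/32$, no vertex of $X_1\setminus\{z\}$ has bucket $e=\beta(z)$. Assume this holds. The given route from $u$ to $z$ is $5a_1$-clear. So $\Rep(u,Z_0\cap\beta^{-1}(e),1,a_1)$ contains an $a_1$-clear route of length at most $\ell_1$. Its last vertex lies in $X_1$ and has bucket $e$, so it is $z$.

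Likewise, $\Bun(v,e)$ contains an $a_1$-clear route to $z$ of length at most $\ell_2$. The full decoder finds a match of value at most $\ell$, which is within the claimed bound since $k\ge2$. If $z=u$, the fast decoder also finds such a match, because $\Rep(u,Z_0,1,a_1)\subseteq\Piv(u)$ contains a route of length zero, namely the empty route.

\medskip\noindent\underline{Case 2: $|X_1|>L$.}
Since $|X_k|\le n\le L^k$, some $1\le j\le k-1$ has $|X_{j+1}|\le L|X_j|$. The rest of the argument is symmetric in $u$ and $v$, so assume $|X_j(u)|\ge|X_j|/2$. Choose $b$ with $2^b\le|X_j(u)|<2^{b+1}$. Then $|X_{j+1}|\le4L\cdot2^b$.

The set $Z_b$ misses $X_j(u)$ with probability at most $\exp(-1)$. Suppose it does not miss. By Lemma~\ref{lem:rep}, $\Rep(u,Z_b,j,a_j/5)\subseteq\Piv(u)$ contains an $(a_j/5)$-clear route of length at most $\rho_j$. Let $R$ be the first such route, and let $c\in Z_b$ be its last vertex.

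The vertex $c$ is determined independently of $\beta$. So the probability that $c$ is defined and shares its bucket with another vertex of $Z_b\cap X_{j+1}$ is at most
\[
\frac{\mathbb E\,|Z_b\cap X_{j+1}|}{32L}\le\frac18.
\]
With probability at least $1-\exp(-1)-1/8>1/2$, neither bad event occurs. Assume this.

Go from $v$ through $z$ to $u$ along the given routes, and then follow $R$. The resulting route ends at $c$, has at most $(j+1)\mu$ steps, and has length at most $\ell+\rho_j=\rho_{j+1}$. It is $5a_{j+1}$-clear, because $5a_{j+1}=a_j/5\le a_0$. By Lemma~\ref{lem:rep}, the family
\[
\Rep\bigl(v,Z_b\cap\beta^{-1}(\beta(c)),j+1,a_{j+1}\bigr)\subseteq\Bun(v,\beta(c))
\]
contains an $a_{j+1}$-clear route of length at most $\rho_{j+1}$. Its last vertex lies in $Z_b\cap X_{j+1}$ and has the same bucket as $c$, so it is $c$. Both decoders therefore find a match of value at most
\[
\rho_j+\rho_{j+1}\le2\max\{\ell_1,\ell_2\}+(2k-3)\ell=(2k-1)\ell-2\min\{\ell_1,\ell_2\}.\qedhere
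\]
\end{proof}

\subsubsection{Decomposing the Witness Path}

Fix a query $(s,t,F)$ in which $s\ne t$ are connected in $G\setminus F$. Fix the hierarchy picked by the decoder, and a shortest $s$-$t$ path $P$ in $G\setminus F$.

\begin{definition}[Blocks]
A subpath $I$ of $P$ is a \emph{block} if $D(x)\ge A|I|$ for all $x\in I$.
\end{definition}

A single vertex is a block, and every subpath of a block is a block.

\begin{lemma}\label{lem:block}
The ends of a block $I$ with at least one edge are joined by an $a_0$-clear hop of length at most $|I|$.
\end{lemma}
\begin{proof}
Let $w$ be a vertex of maximum level $i$ on $I$. Then $I$ is a path in $G_i$. So the level-$i$ hop between its ends has length at most $|I|$, and its type $(i,r)$ has $r<2|I|$. If $x$ is an end of $I$ and $y\in F\cap V(G_i)$, then
\[
\dist_{G_i}(x,y)\ge D(w)-|I|\ge(A-1)|I|=2a_0|I|>a_0r.\qedhere
\]
\end{proof}

For a subpath $\sigma$ with at least one edge, let $\slack(\sigma)$ be $|\sigma|$ minus the length of its longest edge.

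\begin{lemma}\label{lem:cut}
There is a set $B$ of internal vertices of $P$, called breakpoints, which cuts $P$ into segments with the following properties.
\begin{enumerate}
\item The vertices of each segment can be partitioned into at most $2M+1$ blocks.
\item $\displaystyle\sum_{x\in B}D(x)\le\frac{A}{M-2}\sum_{\sigma}\slack(\sigma)$, where $\sigma$ ranges over the segments.
\end{enumerate}
\end{lemma}
\begin{proof}
Starting at $s$, partition the vertices of $P$ greedily into blocks $I_1,\dots,I_J$, each with as many vertices as possible. Let $x_j$ be the first vertex of $I_j$, and put $P_j=P[x_j,x_{j+1}]$ for $j<J$. By maximality, $P_j$ is not a block. So it contains a vertex $y_j$ with $D(y_j)<A|P_j|$.

Divide $P_1,\dots,P_{J-1}$ into \emph{groups} of $M$ consecutive paths, leaving fewer than $M$ paths at the end. In each group, take a shortest path $P_j$ and mark $y_j$. Let $B$ consist of the marked vertices other than $s$ and $t$.

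Suppose a segment meets at least $2M+2$ of the blocks $I_j$. Then $2M-1$ consecutive paths $P_j$ lie entirely in its interior. They include a whole group, and hence a marked vertex, which is impossible. This proves the first property.

For the second, designate one longest edge in each segment. The edges that are not designated have total length $\sum_\sigma\slack(\sigma)$. The subpath of $P$ formed by one group has at most one breakpoint in its interior, so its edges belong to at most two segments. Hence at least $M-2$ paths of the group contain no designated edge. Each of them has length more than $D(y)/A$, where $y$ is the vertex marked in this group. Different groups share no edges, so summing over the groups gives the claim.
\end{proof}

For $x\in B$, the value $D(x)$ is finite. Let $\Pi_x$ be the piece given by Lemma~\ref{lem:anchor}, let $u_x$ be its center, and put $\gamma_x=8K\cdot D(x)$. For $x\in\{s,t\}$ no piece is needed, and we put $u_x=x$ and $\gamma_x=0$. All the $u_x$ are vertices of the query graph.

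\begin{lemma}\label{lem:segment}
Let $\sigma=P[x,x']$ be a segment with $u_x\ne u_{x'}$, and put $\ell=\gamma_x+|\sigma|+\gamma_{x'}$. Each of the following fails with probability at most $(n+1)^{-(f+14)}$.
\begin{enumerate}
\item The full estimate for $u_x,u_{x'}$ is at most $(2k-1)\ell-\slack(\sigma)$.
\item The fast estimate for $u_x,u_{x'}$ is at most $(2k-1)\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a trial \emph{suitable} if it samples the pieces of $x$ and $x'$ (those that exist) and no piece that meets $F$. At most $f\Lambda$ pieces meet $F$, and the wanted pieces are not among them. So a trial is suitable with probability at least $(2f\Lambda)^{-2}\cdot\frac12$.

Take an edge of $\sigma$ containing the midpoint of $\sigma$, and let $z$ be its end nearer to the midpoint. Both $P[x,z]$ and $P[z,x']$ have length at least $\slack(\sigma)/2$.

In a suitable trial we build a route from $u_x$ through $z$ to $u_{x'}$. It begins with the piece step from $u_x$ to $x$ and ends with the piece step from $x'$ to $u_{x'}$. Such a step is omitted if its ends coincide. In between, use the blocks of Lemma~\ref{lem:cut}, splitting the one that contains $z$ into two blocks that share $z$. Replace each block having an edge by the hop of Lemma~\ref{lem:block}, and traverse the edges between blocks as edge steps.

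The route has at most $2+(2M+2)+2M=\mu$ steps. It is $a_0$-clear by Lemma~\ref{lem:block} and because $P$ avoids $F$. Its parts before and after $z$ have lengths at most
\[
\ell_1=\gamma_x+|P[x,z]|\qquad\text{and}\qquad\ell_2=|P[z,x']|+\gamma_{x'},
\]
and $2\min\{\ell_1,\ell_2\}\ge\slack(\sigma)$.

By Lemma~\ref{lem:pair}, a suitable trial gives the first bound with probability at least $1/2$. For the second bound, apply that lemma to the same route with $u_x$ in the role of $z$, and with $\ell_1=0$ and $\ell_2=\ell$. In either case a trial succeeds with probability at least $1/(16f^2\Lambda^2)$. The claim follows from the choice of $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\paragraph{Stretch.}
There are at most $(n+1)^{f}n^2$ queries, each with at most $n$ segments. The hierarchies, witness paths and segments do not depend on the trials. By a union bound, with probability at least $1-2(n+1)^{-11}\ge1-n^{-10}$, both bounds of Lemma~\ref{lem:segment} hold for all segments of all queries. Assume this.

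If $s=t$, or if $s$ and $t$ are disconnected in $G\setminus F$, the answer is exact. Otherwise consider the walk in the query graph that visits the vertices $u_x$ in their order along $P$. A segment with $u_x=u_{x'}$ contributes zero, which satisfies both bounds of Lemma~\ref{lem:segment}.

Let $\Psi=\sum_\sigma\slack(\sigma)\le|P|$. Each breakpoint belongs to two segments. By Lemma~\ref{lem:cut} and the choice of $M$,
\[
(2k-1)\sum_{\sigma=P[x,x']}(\gamma_x+\gamma_{x'})
=16(2k-1)K\sum_{x\in B}D(x)\le\frac{16(2k-1)KA}{M-2}\,\Psi\le\eps\Psi.
\]
The full decoder therefore returns at most
\[
(2k-1)|P|+\eps\Psi-\Psi\le(2k-1)|P|.
\]
The fast decoder returns at most $(2k-1)|P|+\eps\Psi\le(2k-1+\eps)|P|$. The lower bound on the answers was shown in Section~\ref{sec:labels}.

\paragraph{Label Size.}
We have $p=2^{O(k)}K/\eps$ and $q=O(f\log^2n)$. Hence both $\Phi$ and the number $(f+1)^K$ of hierarchies are at most $(f\log n/\eps)^{2^{O(k)}K/\eps}$. Call a factor of this form \emph{small}. A product of constantly many small factors is small, and we let $\Gamma$ bound the products below.

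Each list has $O(k^2\log n)\cdot\Phi$ records, and each record has small size. A table has $N(32L+1)$ lists, and a label has at most $2\Lambda+1$ tables per hierarchy. Up to small factors, $N$ is $\Lambda^2$ and $\Lambda$ is $n^{3/K}$. So a label has $\Lambda^3L$ bits times a small factor, which is at most $n^{1/k+9/K}\,\Gamma$.

\paragraph{Running Times.}
The decoder reads the crowdedness flags to find a good hierarchy, and sorts the at most $f\Lambda$ identifiers of the objects meeting $F$. The query graph has $O(f^2\Lambda^2)$ edges. For one edge and one trial, the fast decoder takes small time, and the full decoder takes $O(L)$ times as long. The totals are $\Lambda^4$ and $\Lambda^4L$ times a small factor, which gives the stated bounds. The final shortest-path computation fits within them.

The construction computes $\poly(n)$ times a small number of covers and representative families. By Theorem~\ref{thm:cover} and Lemma~\ref{lem:rep}, it takes time $\poly(n)\cdot\Gamma$. \qed

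\section{Edge Failures and the Proofs of Theorems \ref{thm:labels} and \ref{thm:oracle}}\label{sec:edges}

Let $\Gamma=(f\log n/\eps)^{c_k/(\eps\delta)}$, and let $K$ be the least power of two with $K\ge12/\delta$. If $\Gamma\ge n^3$, we store all of $G$ in every label and answer with Dijkstra's algorithm, which meets all the claimed bounds. So assume $\Gamma<n^3$. With a large enough constant in $c_k=2^{O(k)}$, this implies $k,K\le\log n$ and $f,1/\eps\le n$. It also makes the construction time polynomial.

For this $K$, Theorem~\ref{thm:main} gives the required bounds for vertex failures and positive lengths. Two reductions remove these restrictions.

\paragraph{Zero Lengths.}
Let $\kappa=\lceil2kn/\eps\rceil+1$, and replace each edge length $w$ by $\kappa w+1$. A distance $d$ becomes a number between $\kappa d$ and $\kappa d+n$. Given an estimate $d'$ of stretch $\alpha\le2k$ in the new graph, return $\lfloor d'/\kappa\rfloor$. This is an integer that is at least $d$ and less than $\alpha d+\eps$.

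For $\alpha=2k-1$ it is therefore at most $(2k-1)d$. For $\alpha=2k-1+\eps$ it is at most $(2k-1+2\eps)d$, and we compensate by halving $\eps$ at the outset.

\paragraph{Edge Failures.}
Number the vertices $1,\dots,n$. For a prime $\pi$, build a graph $G^\pi$ as follows. Attach to each vertex $x$ new vertices $(x,0),\dots,(x,\pi-1)$, its \emph{ports}, by edges of length zero. Replace each edge $xy$ with $x<y$ by an edge of the same length between the port $(x,y\bmod\pi)$ and $y$.

Translate $F$ into a vertex set $F^\pi$ of size at most $f(\pi+1)$. A failed vertex contributes itself and all its ports. A failed edge $xy$ with $x<y$ contributes the port $(x,y\bmod\pi)$.

Mapping each port to its vertex turns a walk in $G^\pi\setminus F^\pi$ into a walk in $G\setminus F$ of the same length. So the distance in $G^\pi\setminus F^\pi$ is never too small.

Conversely, let $P$ be a shortest $s$-$t$ path in $G\setminus F$. Its image in $G^\pi$ avoids $F^\pi$ unless there are a failed edge $xy$ and an edge $xy'$ of $P$, with $x<y$ and $x<y'$, such that $\pi$ divides $y-y'$. Each failed edge gives at most two such differences. They are nonzero, and each has at most $\log n$ prime divisors. Hence, for one of the first $\lfloor2f\log n\rfloor+1$ primes, the $s$-$t$ distance is preserved exactly. All these primes are $O((f\log n)^2)$.

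We build the vertex-failure scheme on $G^\pi$ for each of these primes, with failure bound $f(\pi+1)$. The label of a vertex of $G$ collects its own labels and those of its ports. The label of an edge collects the labels of its port in each $G^\pi$. A query returns the minimum of the answers over all $\pi$.

The reduction multiplies the number of vertices and the number of failures by $(f\log n)^{O(1)}$, and it uses $(f\log n)^{O(1)}$ copies. These factors are absorbed by increasing $c_k$ by a constant factor. The probability of an error is at most $\sum_\pi(n(\pi+1))^{-10}\le n^{-10}$.

Taking $\eps=1$ and using the full decoder proves Theorem~\ref{thm:labels}. For Theorem~\ref{thm:oracle}, store the labels of the $n(\pi+1)$ vertices of each $G^\pi$ in an array. The port of a failed edge is computed from its ends, so edges need no further storage. The two query bounds are those of the two decoders. \qed

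\end{document}
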